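\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{subsection}
\newtheorem{dfn}{Definition}[subsection]
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Zp{\mathbb{Z}_p}
\newcommand\Qp{\mathbb{Q}_p}
\newcommand\Fp{\mathbb{F}_p}
\newcommand\A{\widehat{A}}
\newcommand\I{\widehat{I}}
\newcommand\M{\mathbb{M}}
\newcommand\OO{\mathcal{O}}
\newcommand\g{\mathfrak{g}}
\newcommand\m{\mathfrak{m}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\ab{\mathrm{ab}}

\begin{document}
\title{The converse of the Dehn twist formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kawazumi and Kuno expressed the action of a Dehn twist on the completed
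group ring of a surface group as the exponential of an explicit derivation.
This exponential, the generalized Dehn twist, is defined for any closed curve.
We prove the conjectured converse of their formula: it is induced by a
diffeomorphism only if the curve is homotopic to a power of a simple closed
curve. In fact, for any other curve and any prime $p$, no non-trivial power of
the twist preserves the pro-$p$ completion of the fundamental group.
In particular the twist is not induced by a homology cobordism.
More generally, on any compact oriented surface of negative Euler
characteristic, the roots of multitwists are the only mapping classes whose
logarithm is a finite sum of power series in single loops.
For the proof we compute $p$-adic logarithms on the homology of finite coverings.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a compact oriented surface of genus $g>0$ with one boundary
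component, $\pi$ its fundamental group, and $\mathcal{M}_{g,1}$ its mapping
class group. A symplectic expansion $\theta$ identifies the completed group
ring $\widehat{\Q\pi}$ with a completed tensor algebra $\widehat{T}$, and turns
the action of $\mathcal{M}_{g,1}$ into the total Johnson map
$T^\theta\colon\mathcal{M}_{g,1}\to\Aut(\widehat{T})$.
Kawazumi and Kuno \cite{KK1} attached to each loop $\gamma$ a derivation
$L^\theta(\gamma)$, the cyclic symmetrization of $\frac12(\log\theta(\gamma))^2$,
and proved that the Dehn twist along a simple closed curve $C$ satisfies
$$T^\theta(t_C)=e^{-L^\theta(C)}.$$
Under $\theta$, the derivation $-L^\theta(\gamma)$ corresponds to
$D_\gamma:=\sigma(\frac12(\log\gamma)^2)$, where $\sigma$ is the action of the
Goldman Lie algebra on the group ring. In the form $t_C=e^{D_C}$ the formula was
extended to all oriented surfaces by Kawazumi--Kuno \cite{KK2} and
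Massuyeau--Turaev \cite{MT}.

The automorphism $t_\gamma:=e^{D_\gamma}$ of the Malcev completion of $\pi$ is
defined for every loop, and is called the \emph{generalized Dehn twist} along
$\gamma$. It was conjectured in \cite{Ku} \cite{KK4} that $t_\gamma$ is not
induced by a diffeomorphism unless $\gamma$ is homotopic to a power of a simple
closed curve; see also \cite{KMT}, \S3. Kuno \cite{Ku} treated figure eights,
and further examples appear in \cite{KK2} \cite{MT}. The most general earlier
result we know is that of Kawazumi--Kuno \cite{KK3}, which covers non-simple
immersed loops whose regular neighborhood is $\pi_1$-injective. This excludes
every loop having a disk among its complementary regions.

In the other direction, generalized Dehn twists are close to geometric objects in
low degrees. Let $\Gamma_k$ be the lower central series of $\pi$ and
$N_k=\pi/\Gamma_{k+1}$. Kuno and Massuyeau \cite{KM} showed that if
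$\gamma\in\Gamma_k$, $k\ge2$, then $t_\gamma$ acts on $N_{2k}$, and acts there as
the homology cylinder obtained by surgery on a knot lying over $\gamma$.

In this paper we prove the conjecture. The obstruction is arithmetic, and it rules
out homology cobordisms as well as diffeomorphisms.

\subsection{Statement of the main results}

Let $S$ be a compact connected oriented surface with $\chi(S)<0$, and
$\pi=\pi_1(S,*)$, where $*\in\partial S$ if $\partial S\ne\emptyset$.
For a prime $p$, let $\Pi$ be the pro-$p$ completion of $\pi$. It is a subgroup of
the Malcev completion $\M$ of $\pi$ over $\Qp$, on which the powers
$t_\gamma^s:=e^{sD_\gamma}$, $s\in\Qp$, act.

\begin{thm}\label{thm:A}
Suppose $\partial S\ne\emptyset$. For a loop $\gamma$ on $S$, the following are
equivalent.
\begin{enumerate}
\item[{\rm(1)}] $\gamma$ is homotopic to a power of a simple closed curve.
\item[{\rm(2)}] $t_\gamma$ is induced by a diffeomorphism. For $S=\Sigma$, this
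means $e^{-L^\theta(\gamma)}\in T^\theta(\mathcal{M}_{g,1})$.
\item[{\rm(3)}] $t_\gamma$ is induced by a rational homology cobordism of $S$.
\item[{\rm(4)}] $t_\gamma$ acts on $N_k$ for every $k$.
\item[{\rm(5)}] For some prime $p$ and some non-zero $s\in\Qp$, $t_\gamma^s$
preserves $\Pi$.
\end{enumerate}
\end{thm}

The implication (1)$\Rightarrow$(2) is the formula of Kawazumi and Kuno, and
(2)$\Rightarrow$(1) is the conjecture. Theorem \ref{thm:A} follows from a result
on arbitrary linear combinations, in which $S$ may be closed. Give $S$ a hyperbolic
metric with geodesic boundary. By a \emph{geodesic} we mean an unoriented primitive
closed geodesic. Every continuous automorphism $\varphi$ of $\Pi$ has a $p$-adic
logarithm $\log\varphi$, a derivation of $\widehat{\Qp\pi}$ (see \S2.4).
We write $\equiv$ for equality modulo inner derivations.

\begin{thm}\label{thm:B}
Let $p$ be a prime, $\gamma_1,\dots,\gamma_r$ distinct non-peripheral geodesics on
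$S$, and $D=\sum_ia_iD_{\gamma_i}$ with $a_i\in\Qp\setminus\{0\}$.
\begin{enumerate}
\item[{\rm(1)}] If $D\equiv\log\varphi$ for some $\varphi\in\Aut(\Pi)$, then the
$\gamma_i$ are simple and pairwise disjoint.
\item[{\rm(2)}] Suppose $D$ is nilpotent on $H_1(S;\Qp)$, so that $e^D$ is defined.
Then $\Ad(g)e^D$ preserves $\Pi$ for some $g\in\M$ if and only if the $\gamma_i$
are simple and pairwise disjoint and all the $a_i$ lie in $\Zp$.
\end{enumerate}
\end{thm}

If the $a_i$ are rational, we may apply (2) at every prime. So $e^D$ is induced by
a diffeomorphism, up to conjugation, exactly when the $\gamma_i$ are simple and
disjoint and the $a_i$ are integers. Taking $r=1$ gives the conjecture for closed
surfaces too.

One might hope for a formula of the same type for other mapping classes, using other
power series. There is none.

\begin{thm}\label{thm:C}
Let $\varphi\in\Aut(\Pi)$. We have $\log\varphi\equiv\sum_i\sigma(f_i(\gamma_i))$
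for finitely many loops $\gamma_i$ and power series $f_i\in\Qp[[x-1]]$ if and only
if some positive power of $\varphi$ equals $\prod_jt_{C_j}^{b_j}$ up to an inner
automorphism of $\Pi$, where the $C_j$ are disjoint simple closed curves and
$b_j\in\Zp$. If such a $\varphi$ is induced by a diffeomorphism, then a positive
power of this diffeomorphism is freely isotopic to a multitwist.
\end{thm}

\subsection{Logarithms and finite coverings}

The exponential $e^D$ need not act on the homology of a finite $p$-covering of $S$.
The derivation $D$ does, as a weighted sum of infinitesimal transvections along the
elevations of the $\gamma_i$. If $D\equiv\log\varphi$, we show that this operator
is the logarithm of the action of $\varphi$, so that it commutes with $\varphi$.
Counting dimensions in suitable coverings then shows that $\varphi$ acts
periodically on the $\gamma_i$. It follows that the elevations of the $\gamma_i$
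are eigenvectors of $D$, and a linear independence result forces their intersection
numbers to vanish.

We rely on the work of Boggi and Zalesskii. The classes $[y]_U$ below and the
detection of crossings in $p$-coverings come from \cite{BZ1}. They used the spans
of elevations to distinguish profinite multitwists in \cite{BZ2}.
Lemma \ref{lem:order} is a pro-$p$ relative of Wise's omnipotence \cite{Wi}. For
free groups it also follows from the description of torsion in free products by
Herfort and Ribes \cite{HR}.

\subsection{Organization of the paper}

Section 2 recalls the completions of $\pi$ and the generalized Dehn twists.
In section 3 we compute logarithms on the homology of coverings. Section 4 contains
the two group-theoretic results needed for counting dimensions. The theorems are
proved in section 5.

\subsection{Conventions}

\begin{enumerate}
\item Paths are composed from left to right. A geodesic is given an orientation and
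a representative in $\pi$ whenever these are needed.
\item In a pro-$p$ group, $\langle\ \rangle$ denotes the closed subgroup generated.
Homomorphisms of pro-$p$ groups are continuous.
\item The $p$-adic valuation is denoted by $v$. We write $\ad(w)z=wz-zw$ and
$\Ad(g)z=gzg^{-1}$.
\end{enumerate}

\section{Completions and generalized Dehn twists}

\subsection{The pro-$p$ completion}

An open subgroup $U\subset\Pi$ defines a finite covering $S_U\to S$ with fundamental
group $U\cap\pi$, and $U$ is the pro-$p$ completion of this group. So what we say
about $S$ also applies to $S_U$. We use two known facts.
\begin{itemize}
\item[(F1)] The map $\pi\to\Pi$ is injective, and elements of $\pi$ which are
conjugate in $\Pi$ are conjugate in $\pi$ (Paris \cite{Pa}, Theorems 3.2 and 4.1).
\item[(F2)] If $\partial S\ne\emptyset$, every closed subgroup of $\Pi$ is a free
pro-$p$ group. If $S$ is closed, this holds for closed subgroups of infinite index,
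while an open subgroup of index $n$ needs $2+n|\chi(S)|$ generators
(see \cite{Se}, I, \S4).
\end{itemize}
By (F2), any two elements of $\Pi$ generate a free pro-$p$ group. Hence non-trivial
elements $x,y$ commute if and only if they lie in a common subgroup isomorphic to
$\Zp$, that is, if and only if $x^a=y^b$ for some non-zero $a,b\in\Zp$.
So commutation is an equivalence relation on $\Pi\setminus\{1\}$. Moreover, for
$x\ne1$,
\begin{equation}\label{eq:maln}
\text{if $gxg^{-1}$ commutes with $x$, then $g$ commutes with $x$,}
\end{equation}
since otherwise $g,x$ would be a basis of a free pro-$p$ group of rank two.
We write $x\approx y$ if $x$ commutes with a conjugate of $y$. This is also an
equivalence relation on $\Pi\setminus\{1\}$.

For a finitely generated closed subgroup $U$, put $H_1(U)=U^{\ab}\otimes_{\Zp}\Qp$.
If $U$ is open, then $U^{\ab}$ is torsion free and $H_1(U)=H_1(S_U;\Qp)$.
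If $y\in\Pi$ and $y^d\in U$ for some $d\ge1$, set
$$[y]_U:=\frac1d[y^d]\in H_1(U).$$
This does not depend on $d$, is compatible with inclusions of subgroups, and
satisfies $[y^a]_U=a[y]_U$ for $a\in\Zp$.

\begin{lem}\label{lem:distinct}
If two geodesics satisfy $\gamma\approx\delta$, then $\gamma=\delta$.
\end{lem}

\begin{proof}
Let $x,y\in\pi$ represent them, and suppose $x^a=gy^bg^{-1}$ with $a,b\ne0$.
Let $K$ be the last term of the Frattini series of $\Pi$ containing $x$. Then
$[x]_K\ne0$ and $a[x]_K=b\,g[y]_K$, where $g$ acts as a deck transformation.
Both classes are rational, so $b/a=n/m$ with non-zero integers $m,n$. Hence
$x^m=gy^ng^{-1}$. By (F1), $x^m$ and $y^n$ are conjugate in $\pi$.
\end{proof}

An \emph{elevation} of a geodesic $\gamma$ to $S_U$ is a component $\tilde\gamma$ of
the pull-back of $\gamma\colon S^1\to S$. It covers $\gamma$ with some degree
$\deg\tilde\gamma$. Distinct elevations are distinct geodesics on $S_U$.
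The following is due to Boggi and Zalesskii \cite{BZ1}, \S\S2--3. We include a short
proof.

\begin{prop}\label{prop:BZ}
\begin{enumerate}
\item[{\rm(1)}] Every geodesic has a simple elevation to some $S_U$.
\item[{\rm(2)}] If geodesics $\gamma$ and $\delta$, possibly equal, cross
transversely, then for some open normal subgroup $K$ there are elevations of
$\gamma$ and $\delta$ to $S_K$ with non-zero algebraic intersection number.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Move the basepoint onto the geodesic $\gamma\colon[0,1]\to S$, and let $x$ be its
class. A double point $\gamma(s)=\gamma(t)$, $s<t$, gives the element
$h=\gamma|_{[0,t]}(\gamma|_{[0,s]})^{-1}\in\pi$. It moves the axis of $x$, so it does
not commute with $x$ and is not in $\langle x\rangle$. Choose an open subgroup
$U\ni x$ containing none of these finitely many $h$. The lift of $\gamma$ at the
basepoint of $S_U$ is closed and simple.

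(2) Let $C\subset S_U$ be a simple elevation of $\gamma$, and $\beta$ an elevation of
$\delta$ crossing $C$. The curve $C$ cuts $\beta$ into arcs. Closing such an arc along
$C$ gives an element $h\notin\langle C\rangle$, because two lines in the hyperbolic
plane meet at most once. Choose an open normal subgroup $V$ of $U$ with
$h\notin\langle C\rangle V$ for all these $h$. In $S_V$, each lift of an arc joins two
different elevations of $C$. So an elevation of $\beta$ defines a closed path without
backtracking in the graph $Y$ dual to the elevations of $C$. This path is non-trivial
in the free group $\pi_1(Y)$. In the covering of $Y$ given by the last term of the mod
$p$ Frattini series containing it, it lifts to a non-zero cycle, which has a non-zero
coefficient on some edge. Pull this covering back along $S_V\to Y$. There, two
elevations of $\gamma$ and $\delta$ have non-zero intersection number. In a normal
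covering dominating it, so do their full preimages, and hence two components of these.
\end{proof}

\subsection{The completed group ring}

Let $I$ be the augmentation ideal, and put
$$\A=\varprojlim\Qp\pi/I^n,\qquad\Lambda=\Zp[[\Pi]]=\varprojlim\Zp\pi/I^n.$$
Let $\I^n$ be the filtration of $\A$. Take free generators $x_j$ of $\pi$ if
$\partial S\ne\emptyset$, and standard generators with $\prod_j[x_{2j-1},x_{2j}]=1$ if
$S$ is closed. Put $X_j=x_j-1$. We call a word in the $X_j$ \emph{admissible} if
$\partial S\ne\emptyset$, or if $S$ is closed and the word has no subword $X_1X_2$.

The graded Lie ring $\g=\bigoplus\Gamma_n/\Gamma_{n+1}$ is torsion free. It is the free
Lie ring on $H_1(S;\Z)$, divided by the symplectic element $\omega$ if $S$ is closed
(Labute \cite{La}). The admissible words form a basis of its enveloping ring.
This ring surjects onto the graded ring of $\Z\pi$, bijectively over $\Q$ by Quillen
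\cite{Qu}, and hence bijectively. Therefore each element of $\A$ is uniquely a series
$\sum_uc_uu$ over admissible words. It lies in $\Lambda$ if and only if all
$c_u\in\Zp$, and in $\I^n$ if and only if $c_u=0$ for words of length $|u|<n$.

The Malcev completion $\M$ is the group of group-like elements of $\A$. For $y\in\M$ and
$a\in\Qp$ we write $y^a=\exp(a\log y)$. With $\M_n=\M\cap(1+\I^n)$ we have
$\M_n/\M_{n+1}=\g_n\otimes\Qp$, and the image of $\Pi\cap\M_n$ there is
$\g_n\otimes\Zp$. By compactness,
\begin{equation}\label{eq:closed}
\Pi=\bigcap_n\Pi\,\M_n.
\end{equation}
The \emph{leading term} of $y\in\M_n\setminus\M_{n+1}$ is its class in $\g_n\otimes\Qp$.

\subsection{Generalized Dehn twists}

We recall the definitions from \cite{KK1} \cite{KK2} \cite{MT}. Let $\gamma$ be a loop
avoiding $*$, and $x$ a based loop in general position. For a crossing $q$, let
$\varepsilon_q$ be the local intersection number of $\gamma$ and $x$. Let $y_q\in\pi$ be
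the loop which follows $x$ up to $q$, goes once around $\gamma$, and returns. It is
conjugate to $\gamma$. For a power series $f\in\Qp[[x-1]]$, the derivation
$\sigma(f(\gamma))$ of $\A$ is given by
\begin{equation}\label{eq:sigma}
\sigma(f(\gamma))x=\sum_q\varepsilon_q\,y_qf'(y_q)\,x.
\end{equation}
In particular,
\begin{equation}\label{eq:D}
D_\gamma(x)=\sum_q\varepsilon_q(\log y_q)\,x.
\end{equation}
So $D_\gamma$ preserves the filtration and is compatible with the coproduct. We have
$D_{\gamma^n}=n^2D_\gamma$ for $n\in\Z$. On homology, $D_\gamma$ is the map
$h\mapsto(\gamma\cdot h)[\gamma]$, whose square is zero.

If $\gamma$ is peripheral, then $D_\gamma=\ad(w)$ for a primitive element $w$, possibly
zero. If $S$ is closed, moving $\gamma$ across $*$ changes $D_\gamma$ by a derivation of
this form. In the closed case we take $*$ off all geodesics.

Let $C_1,\dots,C_r$ be disjoint simple closed curves and $a_i\in\Qp$. If $x$ crosses
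$C_{i_1},\dots,C_{i_n}$ in this order, at points $q_1,\dots,q_n$, then
\begin{equation}\label{eq:multi}
\exp\Bigl(\sum_ia_iD_{C_i}\Bigr)(x)=
y_{q_1}^{\varepsilon_{q_1}a_{i_1}}\cdots y_{q_n}^{\varepsilon_{q_n}a_{i_n}}\,x.
\end{equation}
For integers $a_i$ this is the Dehn twist formula $t_C=e^{D_C}$. The general case
follows because both sides are polynomial in the $a_i$ modulo each term of the
filtration. In particular this automorphism preserves $\Pi$ if all $a_i\in\Zp$.

\subsection{The logarithm of an automorphism}

For $\phi\in GL_n(\Zp)$, choose $m\ge1$ with $\phi^m-1$ topologically nilpotent, and put
\begin{equation}\label{eq:log}
\log\phi=\frac1m\sum_{k\ge1}\frac{(-1)^{k-1}}{k}(\phi^m-1)^k
=\lim_{j\to\infty}\frac{\phi^{j!}-1}{j!}.
\end{equation}
It commutes with $\phi$, and preserves every subspace preserved by a positive power of
$\phi$. It is nilpotent if and only if a positive power of $\phi$ is unipotent.
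On unipotent matrices it is the usual logarithm.

Applying this to the action of $\varphi\in\Aut(\Pi)$ on each $\Zp\pi/I^n$, we obtain an
operator $\log\varphi$ on $\A$. By the limit formula it is a derivation compatible with
the coproduct. So $(\log\varphi)(x)\,x^{-1}$ is primitive for $x\in\Pi$.

Suppose $D$ is a linear combination of the $D_\gamma$ which is nilpotent on homology.
Then the semidirect product of $\Qp D$ with the Lie algebra of primitive elements is
pro-nilpotent, and the Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{eq:BCH}
\{e^{D+\ad(w)};\ w\text{ primitive}\}=\{\Ad(g)e^D;\ g\in\M\}.
\end{equation}

\section{Logarithms on the homology of coverings}

\subsection{The operators $D_U$}

For a geodesic $\gamma$ and an open subgroup $U$, define an endomorphism of $H_1(U)$ by
\begin{equation}\label{eq:DU}
D_{\gamma,U}(h)=\sum_{\tilde\gamma}
\frac{\tilde\gamma\cdot h}{\deg\tilde\gamma}\,[\tilde\gamma],
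\end{equation}
where $\tilde\gamma$ runs over the elevations of $\gamma$ to $S_U$. Let $x\in U\cap\pi$.
The crossings of its lift with the elevations correspond to the crossings $q$ of $x$
with $\gamma$. The elevation through such a crossing is represented by the least positive
power of $y_q$ lying in $U$. Hence
\begin{equation}\label{eq:DU2}
D_{\gamma,U}[x]=\sum_q\varepsilon_q[y_q]_U.
\end{equation}
It follows that these operators commute with the surjections $H_1(V)\to H_1(U)$ for open
$V\subset U$. For $D=\sum a_iD_{\gamma_i}$ we write $D_U=\sum a_iD_{\gamma_i,U}$.
We will use the following consequence of (\ref{eq:DU}) twice:
\begin{equation}\label{eq:pos}
D_{\gamma,U}(h)\cdot h=\sum_{\tilde\gamma}\frac{(\tilde\gamma\cdot h)^2}{\deg\tilde\gamma}.
\end{equation}
For a rational class $h$, this vanishes only if every $\tilde\gamma\cdot h$ vanishes.

\subsection{Series with slowly growing denominators}

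The algebra $\A$ only sees unipotent representations of $\pi$. To reach finite coverings
we pass to a subalgebra. For $0<\epsilon\le1$ and $z=\sum c_uu\in\A$, put
$$v_\epsilon(z)=\inf_u\bigl(v(c_u)+\epsilon|u|\bigr),\qquad
\OO=\{z\in\A;\ v_\epsilon(z)>-\infty\text{ for all }\epsilon\}.$$
The product of two admissible words $u,u'$ is an integral series in admissible words of
length at least $|u|+|u'|$. So $v_\epsilon(zz')\ge v_\epsilon(z)+v_\epsilon(z')$, and
$\OO$ is a subalgebra containing $\Lambda$. The truncations of $z\in\OO$ converge to $z$
for each $v_\epsilon$, because $v_{\epsilon/2}(z)>-\infty$.
Let $\m=(p,I)$ be the maximal ideal of $\Lambda$.

\begin{lem}\label{lem:eval}
Let $R$ be a $\Zp$-algebra which is free of finite rank, and $\rho\colon\Lambda\to R$ a
continuous homomorphism. Then $\rho$ extends to an algebra homomorphism
$\OO\to R\otimes\Qp$. Every series $\sum_{k\ge1}z_k/k$ with $z_k\in\m^k$ converges to an
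element of $\OO$, and $\rho$ may be applied to it term by term.
\end{lem}

\begin{proof}
Since $R/pR$ is finite, $\rho(\m^n)\subset pR$ for some $n$. Thus
$\rho(u)\in p^{\lfloor|u|/n\rfloor}R$, and $\rho(z):=\sum c_u\rho(u)$ converges for
$z\in\OO$. Its valuation is at least $v_{1/n}(z)-1$. So the extension is continuous for
$v_{1/n}$, and it is multiplicative by the density of the truncations. Finally,
$v_\epsilon(z_k/k)\ge\epsilon k-v(k)$ tends to infinity for each $\epsilon$.
\end{proof}

In particular $\log y\in\OO$ for $y\in\Pi$, and so $D_\gamma(\pi)\subset\OO$.
Next let $\varphi\in\Aut(\Pi)$, and choose $m\ge1$ such that $\varphi^m$ acts trivially on
$H_1(S;\Fp)$. Then $\varphi^m$ acts trivially on $\m/\m^2$, hence on each
$\m^k/\m^{k+1}$. So $(\varphi^m-1)^k\Lambda\subset\m^k$, and Lemma \ref{lem:eval} applies
to the series (\ref{eq:log}) for $(\log\varphi)(x)$, $x\in\pi$.

\begin{lem}\label{lem:inner}
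If $w\in\A$ and $\ad(w)x\in\OO$ for all $x\in\pi$, then $w\in\OO$.
\end{lem}

\begin{proof}
Let $(X,X')=(X_1,X_2)$ if $\partial S\ne\emptyset$, and $(X,X')=(X_3,X_4)$ if $S$ is
closed. Multiplication by $X$ or $X'$ on either side preserves admissibility. So the
commutators of $w$ with $X$ and $X'$ are computed as in a free algebra. In a free algebra
over $\Fp$, no non-zero homogeneous element of positive degree commutes with two distinct
letters. Hence, for $n\ge1$, the least valuation of a coefficient of $w$ in degree $n$
equals the least valuation of a coefficient of $\ad(w)X$ or $\ad(w)X'$ in degree $n+1$.
\end{proof}

\subsection{The key formula}

If $K\subset\Pi$ is an open characteristic subgroup, then $\varphi\in\Aut(\Pi)$ induces an
automorphism $\varphi_K$ of the lattice $K^{\ab}$.

\begin{thm}\label{thm:key}
Suppose $\log\varphi\equiv D=\sum a_iD_{\gamma_i}$. Then $\log\varphi_K=D_K$ for every open
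characteristic subgroup $K$.
\end{thm}

\begin{proof}
Write $\log\varphi=D+\ad(w)$. By \S3.2, $w\in\OO$. Let $G=\Pi/K$, let $J$ be the kernel of
$\Lambda\to\Zp[G]$, and let $\rho\colon\Lambda\to R=\Lambda/J^2$ be the projection. Choose
coset representatives $\tilde g\in\Pi$ for $g\in G$, with $\tilde1=1$. Then
$$R=\bigoplus_{g\in G}(\Zp\oplus K^{\ab})\,\tilde g,$$
where $\rho(z)=1+[z]$ for $z\in K$. The product of two elements of $K^{\ab}$ is zero, and
conjugation by $\tilde g$ acts on $K^{\ab}$ as the deck transformation $g$. So Lemma
\ref{lem:eval} applies to $\rho$.

Let $x\in K\cap\pi$. Applying $\rho$ term by term to (\ref{eq:log}), we get
$$\rho\bigl((\log\varphi)(x)\bigr)=(\log\varphi_K)[x].$$
If $y\in\Pi$ and $y^d\in K$, then $\rho(\log y)=\frac1d\log(1+[y^d])=[y]_K$. By
(\ref{eq:D}) and (\ref{eq:DU2}),
$$\rho(D(x))=D_K[x].$$
Finally, write $\rho(w)=\sum_g(c_g+h_g)\tilde g$ with $c_g\in\Qp$, $h_g\in H_1(K)$. Then
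$$\rho(\ad(w)x)=\sum_gc_g\bigl(g[x]-[x]\bigr)\tilde g,$$
whose component at $g=1$ is zero. Comparing the components at $g=1$ gives
$(\log\varphi_K)[x]=D_K[x]$. The classes $[x]$ span $H_1(K)$.
\end{proof}

\begin{cor}\label{cor:image}
Suppose $\log\varphi\equiv D$. For every open subgroup $U$ and every $n\ge0$, the image of
$D_U$ lies in the span of the classes $[g\varphi^n(\gamma_i)g^{-1}]_U$, where $g\in\Pi$ and
$1\le i\le r$.
\end{cor}

\begin{proof}
For $n=0$ this is clear from (\ref{eq:DU2}). Choose an open characteristic subgroup
$K\subset U$. By Theorem \ref{thm:key}, $\varphi_K$ commutes with $D_K$ and so preserves
its image. This proves the assertion for $K$. Now project to $H_1(U)$.
\end{proof}

\section{Finite quotients and linear independence}

\subsection{Elements of large order}

\begin{dfn}
A non-empty finite subset $X$ of a finitely generated pro-$p$ group $U$ is
\emph{saturated} if the following holds for every open subgroup $V\subset U$.
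The quotient $Q(V)$ of $V^{\ab}$ by the closed subgroup generated by the images of all
$V\cap g\langle x\rangle g^{-1}$, $x\in X$, $g\in U$, is torsion free.
\end{dfn}

We need two examples.

(a) \emph{A simple closed curve $C$ on $S_U$ gives a saturated subset of $U$.}
Here $Q(V)$ is the quotient of $H_1(S_V;\Zp)$ by the classes of the elevations of $C$.
For any union $T$ of disjoint simple closed curves in the interior of $S_V$, the quotient
of $H_1(S_V;\Z)$ by their classes embeds in $H_1(S_V,T;\Z)$. By excision and Lefschetz
duality this is a first cohomology group, so it is torsion free.

(b) \emph{A non-empty subset of a basis of a free pro-$p$ group is saturated.}
In a finite covering of a bouquet of circles, the elevations of the circles are embedded
cycles without common edges. They are therefore part of a basis of the first homology.

\begin{lem}\label{lem:order}
Let $X\subset U$ be saturated. Suppose that none of $\beta_1,\dots,\beta_N\in U$ is
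conjugate into $\langle x\rangle$ for any $x\in X$. Then there is $d\ge1$ with the following
property. For every $B$, the group $U$ has a finite quotient in which $x^d=1$ for all
$x\in X$, and every $\beta_j$ has order at least $B$.
\end{lem}

\begin{proof}
By compactness there is an open normal subgroup $K$ such that the hypothesis on the
$\beta_j$ still holds in $U/K$. Put $d=|U/K|$, and let $\mathcal{N}\subset K$ be the closed
normal subgroup of $U$ generated by the $x^d$, $x\in X$. It suffices to show that each
$\beta=\beta_j$ has infinite order in the profinite group $U/\mathcal{N}$.

Let $V=K\langle\beta\rangle$. Since $V/K$ is a non-trivial cyclic $p$-group, there is a
homomorphism $\lambda\colon V\to\Z/p$ with $\lambda(K)=0$ and $\lambda(\beta)=1$.
An element of $V$ on which $\lambda$ is non-zero generates $V/K$. By the choice of $K$, it
does not lie in a conjugate of any $\langle x\rangle$. So $\lambda$ factors through $Q(V)$.
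Thus $\beta$ is non-zero in $Q(V)$, and has infinite order there. On the other hand
$\mathcal{N}$ maps to zero in $Q(V)$.
\end{proof}

\subsection{Linear independence in homology}

\begin{prop}\label{prop:indep}
Let $x,y_1,\dots,y_N$ be non-trivial elements of $\Pi$. Suppose that no $y_j$ commutes with
$x$, and that $x^ay_jx^{-a}$ does not commute with $y_1$ for any $j\ge2$ and $a\in\Zp$.
Then there is an open subgroup $U\ni x$ such that $[y_1]_U$ is not in the span of
$[x]_U,[y_2]_U,\dots,[y_N]_U$.
\end{prop}

\begin{proof}
Replacing any $y_j$ by a positive power changes neither the hypothesis nor the conclusion.
We first reduce to a free pro-$p$ group. For $j\ge2$, consider the set of $g\in\Pi$ such
that $gy_jg^{-1}$ commutes with $x$ or with $y_1$. It is closed and disjoint from
$\langle x\rangle$. Choose an open subgroup $U_0\ni x$ disjoint from all these sets, and
replace $y_1$ by a power lying in $U_0$.

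The group $\langle x,y_1\rangle$ is free of rank two. Its mod $p$ homology is the inverse
limit of that of the open subgroups containing it. So it lies in an open subgroup
$U_1\subset U_0$ such that $x$ and $y_1$ are independent in $H_1(U_1;\Fp)$. If $S$ is
closed, $\langle x,y_1\rangle$ has infinite index. In this case we take the index of $U_1$
so large that no open subgroup of $U_1$ is generated by $N+1$ elements. Replace
$y_2,\dots,y_N$ by powers lying in $U_1$, and put
$$F=\langle x,y_1,\dots,y_N\rangle.$$
By (F2), $F$ is free. The elements $x,y_1$ are part of a basis of $F$. Since
$F\subset U_0$, no $y_j$ with $j\ge2$ is conjugate in $F$ into $\langle x\rangle$ or
$\langle y_1\rangle$.

Apply Lemma \ref{lem:order} to $X=\{x,y_1\}$, with $B>Nd^2$. We get a finite quotient
$G=F/V$ in which $x^d=y_1^d=1$ and each $y_j$, $j\ge2$, has order at least $B$. For $z\in F$,
let $e_z\in\Qp[G]$ be the average of the powers of $z$. Let $\partial\colon F\to\Zp[G]$ be
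the Fox derivative with respect to $y_1$. Thus $\partial(zz')=\partial z+z\,\partial z'$,
$\partial y_1=1$ and $\partial x=0$. On $F'=V\langle x\rangle$ the map
$z\mapsto e_x\partial z$ is a homomorphism. The induced linear map
$H_1(F')\to\Qp[G]$ satisfies
$$[z]_{F'}\longmapsto e_xe_z\,\partial z\qquad(z\in F).$$
Suppose $[y_1]_{F'}$ is in the span of $[x]_{F'}$ and the $[y_j]_{F'}$, $j\ge2$. Then
$$\Qp[G]\,e_xe_{y_1}\subset\sum_{j\ge2}\Qp[G]\,e_{y_j}\,\partial y_j.$$
The right hand side has dimension at most $N|G|/B$. The element $e_xe_{y_1}$ is non-zero and
is supported on at most $d^2$ elements of $G$. Choose a basis of the left hand side among
its left translates. Their supports cover $G$, so the dimension is at least $|G|/d^2$.
This contradicts $B>Nd^2$. So the conclusion holds with $F'$ in place of $U$.

Finally, $(F')^{\ab}$ is a free $\Zp$-module of finite rank, and is the inverse limit of the
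$U^{\ab}$ over open subgroups $U\supset F'$. The kernels of the maps
$(F')^{\ab}\to U^{\ab}$ form a filtered family with zero intersection. They are direct
summands, since $U^{\ab}$ is torsion free. So a kernel of least rank is zero, and the
corresponding $U$ has the required property.
\end{proof}

\section{Proof of the main results}

In \S5.1 and \S5.2 we keep the notation of Theorem \ref{thm:B}, and assume
$D\equiv\log\varphi$.

\subsection{The curves are periodic}

\begin{prop}\label{prop:periodic}
For each $k$ there is $m\ge1$ with $\varphi^m(\gamma_k)\approx\gamma_k$.
\end{prop}

\begin{proof}
We claim that for every $n\ge0$ there is $i$ with $\varphi^n(\gamma_i)\approx\gamma_k$.
Granting this, the same $i$ occurs for two exponents $n<n'$, and then
$\varphi^{n'-n}(\gamma_k)\approx\varphi^{n'}(\gamma_i)\approx\gamma_k$.

Suppose the claim fails for $n$. By Proposition \ref{prop:BZ}, $\gamma_k$ has a simple
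elevation $C$ to some $S_U$. Since $\gamma_k$ is not peripheral, each component of
$S_U\setminus C$ has negative Euler characteristic. Let $\beta_1,\dots,\beta_N\in U$ be a
list consisting of
\begin{enumerate}
\item[(i)] the elevations of $\gamma_1,\dots,\gamma_r$ to $S_U$ other than $C$;
\item[(ii)] a positive power of $g\varphi^n(\gamma_i)g^{-1}$ lying in $U$, for each $i$ and
each $g$ in a set of representatives of $U\backslash\Pi$;
\item[(iii)] one geodesic in each component of $S_U\setminus C$.
\end{enumerate}
None of these is conjugate in $U$ into $\langle C\rangle$. For (ii) this is our assumption,
and for (i) and (iii) it is Lemma \ref{lem:distinct} for $S_U$. Apply Lemma \ref{lem:order}
to $X=\{C\}$, with $B>(N+2)d$. We get a finite quotient $G=U/V$ in which $C^d=1$ and each
$\beta_j$ has order at least $B$.

Let $D_{C,V}$ be the operator (\ref{eq:DU}) for the curve $C$ and the covering
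$S_V\to S_U$. Then $D_V$ is a non-zero multiple of $D_{C,V}$ plus a linear combination of
the corresponding operators for the curves in (i). By Corollary \ref{cor:image}, the image
of $D_V$ lies in the span of the $G$-orbits of the classes of the elements in (ii).
So the image of $D_{C,V}$ lies in the span of the $G$-orbits of the $[\beta_j]_V$.
As $\beta_j$ fixes $[\beta_j]_V$, each orbit has at most $|G|/B$ elements. Hence
$$\operatorname{rank}D_{C,V}\le N|G|/B.$$

On the other hand, $D_{C,V}$ is defined over $\Q$. By (\ref{eq:pos}), its kernel on
$H_1(S_V;\Q)$ consists of the classes having zero intersection number with every elevation
of $C$. This is the kernel of the surjection $H_1(S_V;\Q)\to H_1(Y;\Q)$, where $Y$ is the
graph dual to these elevations. The graph $Y$ has at least $|G|/d$ edges. The number of its
vertices over a component of $S_U\setminus C$ is the index in $G$ of the image of the
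fundamental group of that component. By (iii) this is at most $|G|/B$, and there are at most
two components. Hence
$$\operatorname{rank}D_{C,V}=b_1(Y)\ge|G|/d-2|G|/B.$$
The two estimates contradict $B>(N+2)d$.
\end{proof}

\begin{cor}\label{cor:eigen}
Let $x\in\pi$ represent $\gamma_k$. For every open subgroup $U$, we have
$D_U[x]_U\in\Qp[x]_U$.
\end{cor}

\begin{proof}
It suffices to treat an open characteristic subgroup $K$. By Proposition
\ref{prop:periodic}, $\varphi^m(x)^a=gx^bg^{-1}$ with $g\in\Pi$ and $a,b\ne0$. So the
operator $\Phi=g^{-1}\varphi_K^m$ on $H_1(K)$ preserves $\Qp[x]_K$. Choose $j\ge1$ such that
$\varphi^{mj}$ acts trivially on $\Pi/K$. Then $\Phi^j=g'\varphi_K^{mj}$, where $g'$ is a
deck transformation, and $g'$ commutes with $\varphi_K^{mj}$. Raising this to the power
$|\Pi/K|$, we see that a positive power of $\varphi_K$ preserves $\Qp[x]_K$. Hence so does
$\log\varphi_K$, which equals $D_K$ by Theorem \ref{thm:key}.
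\end{proof}

\subsection{The curves are simple and disjoint}

\begin{proof}[Proof of Theorem \ref{thm:B} (1)]
Fix $k$, and let $x$ be a based loop representing $\gamma_k$, in general position with all
the $\gamma_i$. Let $q$ run over the crossings of $x$ with the $\gamma_i$, and let
$\gamma_{i(q)}$ be the curve crossed at $q$. By Corollary \ref{cor:eigen} and
(\ref{eq:DU2}),
\begin{equation}\label{eq:rel}
\sum_qa_{i(q)}\varepsilon_q[y_q]_U\in\Qp[x]_U\quad\text{for every open subgroup }U\ni x.
\end{equation}
Call $q$ and $q'$ equivalent if $y_{q'}$ commutes with $x^ay_qx^{-a}$ for some $a\in\Zp$.
In this case $i(q)=i(q')$ by Lemma \ref{lem:distinct}, so $y_{q'}=hy_qh^{-1}$ with
$h\in\pi$. By (\ref{eq:maln}), $x^{-a}h$ commutes with $y_q$. Hence
$y_{q'}=x^ay_qx^{-a}$, and $[y_{q'}]_U=[y_q]_U$ whenever $x\in U$.

If $y_q$ commutes with $x$, then $[y_q]_U\in\Qp[x]_U$. Choose one $y_q$ from each of the
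remaining equivalence classes. Proposition \ref{prop:indep} applies to these elements, with
any one of them in the role of $y_1$. Since $a_{i(q)}\ne0$, (\ref{eq:rel}) shows that the sum
of the signs $\varepsilon_q$ over each of these classes is zero. Each class involves only one
of the curves. Therefore, for each $i$ separately,
$$D_{\gamma_i,U}[x]_U\in\Qp[x]_U\quad\text{for every open subgroup }U\ni x.$$
Take the intersection number with $[x]_U$. By (\ref{eq:pos}), the lift of $x$ to $S_U$ has
zero intersection number with every elevation of $\gamma_i$.

Now let $K$ be any open normal subgroup, and take $U=K\langle x\rangle$. The preimage in
$S_K$ of the lift of $x$ to $S_U$ is connected, and represents a single elevation
$\tilde x$ of $\gamma_k$. For an elevation $\beta$ of $\gamma_i$ to $S_K$, the number
$\beta\cdot\tilde x$ equals the intersection number of the image of $\beta$ in $S_U$ with
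$[x]_U$. So it is zero. The deck group permutes the elevations of $\gamma_k$ transitively.
Hence all elevations of $\gamma_i$ and $\gamma_k$ to $S_K$ have zero intersection number.
By Proposition \ref{prop:BZ} (2), $\gamma_i$ and $\gamma_k$ do not cross. This holds for all
$i$ and $k$, including $i=k$.
\end{proof}

\subsection{The exponents}

\begin{lem}\label{lem:lead}
\begin{enumerate}
\item[{\rm(1)}] Two commuting homogeneous elements of $\g\otimes\Fp$ are linearly dependent.
\item[{\rm(2)}] The leading term of an essential simple closed curve is non-zero modulo $p$.
\item[{\rm(3)}] Let $P$ be a pair of pants in the interior of $S$ with essential boundary
curves. Two of these curves have leading terms which are linearly independent modulo $p$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In a free Lie algebra over a field this follows from the Shirshov--Witt theorem that
subalgebras are free (see \cite{Re}). Suppose $S$ is closed. Since $\dim\g_1\otimes\Fp\ge4$,
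the two elements lie in the kernel of a non-zero homomorphism $\g\otimes\Fp\to\Fp$ supported
in degree one. We may take it to be dual to $A_1$ in a symplectic basis $A_i,B_i$. Let
$\mathfrak{f}$ be the free Lie algebra on $B_1$ and the symbols $\ad(A_1)^jA_i$,
$\ad(A_1)^jB_i$ for $i\ge2$, $j\ge0$. Let $A_1$ act on it by raising $j$ and by
$[A_1,B_1]=-\sum_{i\ge2}[A_i,B_i]$. The semidirect product
$\mathfrak{f}\rtimes\Fp A_1$ has the same presentation as $\g\otimes\Fp$. So the kernel is
$\mathfrak{f}$, and the free case applies.

(2) By example (a) of \S4.1, disjoint simple closed curves span a direct summand of
$H_1(S;\Z)$. So the class of a simple closed curve is either zero or part of a basis. If it is
zero, the curve bounds a subsurface of positive genus, whose complement also has positive
genus if $S$ is closed. Up to sign, the leading term is then the symplectic element of this
subsurface, which is non-zero in $\g_2\otimes\Fp$.

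(3) The three boundary classes have sum zero. If some but not all of them vanish, two leading
terms have different degrees, and we use (2). If none vanishes, they span a direct summand of
rank two, since three generators of $\Z$ cannot have sum zero. If all vanish, then
$S\setminus P$ has three components, and $\partial S$ lies in one of them. The other two have
positive genus, and so does the first if $S$ is closed. The symplectic elements of the other
two are therefore independent in $\g_2\otimes\Fp$.
\end{proof}

\begin{lem}\label{lem:pants}
Let $P$ be as above, and regard $\pi_1(P)$ as a subgroup of $\pi$ by any path. If $g\in\M$ and
$g\pi_1(P)g^{-1}\subset\Pi$, then $g\in\Pi$.
\end{lem}

\begin{proof}
Suppose not. By (\ref{eq:closed}) there is a largest $n$ with $g\in\Pi\,\M_n$. Multiplying $g$
on the left by an element of $\Pi$, we may assume $g\in\M_n$. Its leading term is then
$p^{-e}Z$, where $e\ge1$ and $Z\in\g_n\otimes\Zp$ is non-zero modulo $p$. Let $z\in\pi_1(P)$
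have leading term $X\in\g_l$. The commutator $gzg^{-1}z^{-1}$ lies in $\Pi\cap\M_{n+l}$, and
its class in $\g_{n+l}\otimes\Qp$ is $p^{-e}[Z,X]$. Hence $[Z,X]$ vanishes modulo $p$. By
Lemma \ref{lem:lead} (1), $X$ is a multiple of $Z$ modulo $p$. This contradicts Lemma
\ref{lem:lead} (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} (2)]
Sufficiency follows from (\ref{eq:multi}). Conversely, suppose $\varphi=\Ad(g)e^D$ preserves
$\Pi$. By (\ref{eq:BCH}), $\log\varphi\equiv D$. So the $\gamma_i$ are simple and disjoint by
(1). Extend them to a pants decomposition, and fix $k$. Let $P$ and $P'$ be the pairs of
pants, possibly equal, on the two sides of $\gamma_k$. Base $\pi_1(P)$ by a path from $*$ to a
point next to $\gamma_k$. Base $\pi_1(P')$ by the same path continued across $\gamma_k$.

By (\ref{eq:multi}), $e^D$ acts on $\pi_1(P)$ as $\Ad(h)$ for some $h\in\M$. It acts on
$\pi_1(P')$ as $\Ad(hc^{\pm a_k})$, where $c\in\pi$ represents $\gamma_k$. By Lemma
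\ref{lem:pants}, both $gh$ and $ghc^{\pm a_k}$ lie in $\Pi$. So $c^{a_k}\in\Pi$. Its leading
term is $a_k$ times that of $c$, and Lemma \ref{lem:lead} (2) gives $a_k\in\Zp$.
\end{proof}

\subsection{Realizability of generalized Dehn twists}

A \emph{rational homology cobordism} of $S$ is a compact oriented $3$-manifold $W$ with an
identification $\partial W\cong\partial(S\times[-1,1])$, such that both inclusions
$i_\pm\colon S\to W$ are isomorphisms on rational homology. We use the theorem of Stallings
\cite{St}. If a homomorphism of finitely generated groups is bijective on $H_1$ and surjective
on $H_2$ with coefficients in $\Q$ (resp.\ $\Fp$), then it induces an isomorphism of Malcev
(resp.\ pro-$p$) completions. Thus $W$ induces the automorphism $i_-^{-1}i_+$ of the Malcev
completion of $\pi$. Similarly, we say that an automorphism \emph{acts on} $N_k$ if it
preserves the image of $N_k$ in the $k$-th nilpotent quotient of the Malcev completion.

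\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\gamma=C^n$ with $C$ simple, then $t_\gamma=t_C^{n^2}$. So (1) implies (2). Clearly (2)
implies (3) and (4).

Assume (3). The groups $H_*(W,i_\pm S;\Z)$ are finite. So for all but finitely many $p$, the
maps $i_\pm$ are isomorphisms on mod $p$ homology, and hence on pro-$p$ completions. For such
$p$, $t_\gamma$ preserves $\Pi$, and (5) holds.

Assume (4), and let $p$ be any prime. Then $t_\gamma^{\pm1}(\Pi)\subset\Pi\,\M_n$ for all $n$.
By (\ref{eq:closed}), (5) holds.

Finally assume (5). We may suppose $\gamma$ is homotopic to $\delta^n$, where $n\ne0$ and
$\delta$ is a non-peripheral geodesic, since otherwise (1) is clear. The restriction of
$t_\gamma^s$ to $\Pi$ has logarithm $sn^2D_\delta$. By Theorem \ref{thm:B} (1), $\delta$ is
simple.
\end{proof}

In \cite{KK2} \cite{KK3} the twist acts on a completed fundamental groupoid with basepoints on
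all boundary components. A diffeomorphism realizing it there also realizes it on $\pi$.
So Theorem \ref{thm:A} settles that form of the conjecture as well. Interior punctures may be
replaced by boundary components, and if $\chi(S)\ge0$ every loop is homotopic to a power of a
simple one.

\subsection{Other power series}

Let $\mathrm{pr}\colon\A\to\A$ be the first Eulerian idempotent, that is, the logarithm of the
identity map for the convolution product (see \cite{Re}). It preserves the filtration, sends
$y\in\pi$ to $\log y$, and fixes the primitive elements. Hence its image consists of primitive
elements, and it commutes with conjugation by $\pi$. For a power series $F$ in $y-1$ we have
$\mathrm{pr}(F(y))=F'(1)\log y$, since this holds for $F(y)=y^n$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
The ``if'' part follows from (\ref{eq:BCH}). Conversely, let
$E=\log\varphi=\sum_i\sigma(f_i(\gamma_i))+\ad(w)$. By (\ref{eq:sigma}), for $x\in\pi$,
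$$E(x)x^{-1}=\sum_q\varepsilon_q\,y_qf_{i(q)}'(y_q)+w-xwx^{-1}.$$
The left hand side is primitive. Applying $\mathrm{pr}$, we get
$$E=\sum_i\bigl(f_i'(1)+f_i''(1)\bigr)D_{\gamma_i}+\ad(\mathrm{pr}(w)).$$
Collecting terms as in \S2.3, we have $E=D+\ad(w')$ with $w'$ primitive and
$D=\sum a_jD_{C_j}$. Here the $C_j$ are distinct non-peripheral geodesics and $a_j\ne0$; the
sum may be empty. By Theorem \ref{thm:B} (1), the $C_j$ are simple and disjoint. So $E$ is
nilpotent on homology.

Choose $m\ge1$ such that $\varphi^m$ is unipotent on homology and all $ma_j$ lie in $\Zp$.
By (\ref{eq:BCH}),
$$\varphi^m=e^{mE}=\Ad(g)\prod_jt_{C_j}^{ma_j}$$
for some $g\in\M$. Then $\Ad(g)$ preserves $\Pi$, so $g\in\Pi$ by Lemma \ref{lem:pants}.

Suppose $\varphi$ is induced by a diffeomorphism $f$. By (\ref{eq:multi}) and (F1), $f^m$
preserves the free homotopy class of every oriented loop disjoint from the $C_j$. So a power
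of $f$ is isotopic to a diffeomorphism which preserves each $C_j$ and each complementary
piece, and fixes the classes of a filling system of curves in each piece. By the Alexander
method (see \cite{FM}), a further power is isotopic to the identity on each piece. That power
is freely isotopic to a product of twists along the $C_j$.
\end{proof}

\subsection{Remarks on the hypotheses}

No fixed $k$ suffices in Theorem \ref{thm:A} (4). If $1\ne\gamma\in\Gamma_{k+1}$, then
$t_\gamma$ acts trivially on $N_k$ by (\ref{eq:D}). For $k\ge2$ such a loop is not a power of
a simple closed curve, whose leading term has degree at most two.

The condition $\chi(S)<0$ is needed in Theorem \ref{thm:B}. On the closed torus with standard
curves $\alpha,\beta$, the derivation $p^2(D_\alpha+D_\beta)$ is the logarithm of an element of
$SL_2(\Zp)\subset\Aut(\Pi)$, although $\alpha$ and $\beta$ cross.

We have not estimated the first $k$ for which a given $t_\gamma$ fails to act on $N_k$. Nor do
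our results decide which products of non-commuting generalized Dehn twists are mapping classes.

\end{document}
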